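\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\co}{\mathrm{co}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\par\nobreak}

\begin{document}
\title{Santal\'o bodies and Fourier restriction\\ to convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Convexity Theory and Harmonic Analysis meet in the restriction problem. For $p>1$
close to $1$, the Fourier transform of a function in $L^p(\R^n)$ can be restricted to a
sphere, but not to a piece of a hyperplane. An inequality that is to hold for all
convex hypersurfaces must therefore discount their flat parts. The natural way to do so
is to integrate against the affine surface measure $\omega_K$ of the convex body $K$,
and to ask whether
\begin{equation}
\Bigl(\int_{\partial K}|\hat f|^q\,d\omega_K\Bigr)^{1/q}\le C\,\|f\|_p,
\qquad q=\frac{n-1}{n+1}\,p',\quad \frac1p+\frac1{p'}=1,
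\end{equation}
with a constant $C$ that does not depend on $K$. Such a statement is called a universal
restriction theorem.

In the plane, Sj\"olin [Sj] proved it for $p<\frac43$ (see also Oberlin [O 1]). Carbery
and Ziesler [C-Z] showed that for $n\ge3$ there is no universal theorem for hypersurfaces
which merely have non-negative curvature. They also observed that (1) contains the affine
isoperimetric inequality, up to the constant. The question for convex hypersurfaces was
left open.

Since then (1) has been obtained for special classes. Surfaces of revolution were treated
by Abi-Khuzam and Shayya [A-S], Carbery, Kenig and Ziesler [C-K-Z 1] and Shayya [Sh], and
homogeneous polynomial surfaces in $\R^3$ in [C-K-Z 2]. Li [Li] considered smooth surfaces
in $\R^3$ with an $\varepsilon$-loss, and Lee and Oh [L-O] convex analytic hypersurfaces
of finite type in $\R^3$ and $\R^4$. Closest to the present paper is the work of Oberlin
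[O 2], [O 3]. He proved uniform estimates up to the exponent $\frac43$, with constants
depending on the multiplicities of certain maps attached to the surface. Convexity does not
bound these multiplicities. To our knowledge, there was no dimension $n\ge3$ and no $p>1$
for which (1) was known for all convex bodies.

We show that a universal restriction theorem exists in every dimension:

{\it inequality (1) holds for all convex bodies in $\R^n$, without any smoothness
assumption, if $1<p<\frac{4n}{3n+1}$. In $\R^3$ it holds for $1<p<\frac43$.}

In $\R^3$ this is the whole Stein--Tomas range except for its endpoint. At the endpoint we
lose the square root of a logarithm, which we have not been able to remove. For $n\ge4$ our
range stops short of the Stein--Tomas exponent $\frac{2(n+1)}{n+3}$.

We extend (1) using an idea of Meyer and Werner [M-W 1], [M-W 2]. They wrote the volume of the
polar body $K^x$ as the integral of a singular kernel, and recovered affine surface areas
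from the thin layers on which such integrals are large. We use these layers, which are cut
off by the Santal\'o bodies, in place of the curvature weight. This gives an inequality
that is stronger than (1), keeps its meaning for polytopes, and allows an affine invariant
statement at the endpoint. The integral formula shows that the layers are foliated by
smooth convex hypersurfaces with enough curvature. On these we follow Oberlin's scheme.
His multiplicity hypothesis is replaced by a disjointness property of normal cones,
combined with the weak nets of Alon, B\'ar\'any, F\"uredi and Kleitman [A-B-F-K].

The first part of the paper compares the layers with affine surface measures. The second
part contains the estimates for smooth convex graphs and the two theorems.

\newpage

Throughout, $n\ge3$ and $m=n-1$. We write $|A|$ for Lebesgue measure, $\co[A]$ for the
convex hull, $B(a,r)$ for the Euclidean ball and $v_n=|B(0,1)|$. The function $f$ is a
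Schwartz function and $\hat f(x)=\int f(y)e^{-i\langle x,y\rangle}dy$. The letters $c$ and
$C$ denote positive constants that depend only on $n$ and on the exponents $p$ and $\delta$,
when these occur. They may change from line to line.

Let $K$ be a convex body in $\R^n$ and $\mu_K$ the surface measure on $\partial K$. By
Alexandrov's theorem, $\partial K$ is twice differentiable at $\mu_K$-almost every point
$x$. There it has an outer normal $N(x)$ and a Gauss curvature $\kappa(x)$. The affine
surface measure is
$$d\omega_K=\kappa^{\frac1{n+1}}\,d\mu_K,$$
and its total mass is the affine surface area $O_1(K)$.

For $x\in\mathrm{int}(K)$ let
$K^x=\{y:\langle y,z-x\rangle\le1\mbox{ for all }z\in K\}$ and $\Phi(x)=|K^x|$. The
Santal\'o bodies are
$$S(K,t)=\{x\in\mathrm{int}(K):\Phi(x)\le t\}.$$
In [M-W 2] they are denoted by $S_{n+1}(K,t)$. Meyer and Werner proved that, with some
$c_n>0$,
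\begin{equation}
\lim_{t\to\infty}t^{\frac2{n+1}}\,|K\setminus S(K,t)|=c_n\,O_1(K).
\end{equation}

\head{Remark 1}
{\it Their starting point is the formula
\begin{equation}
\Phi(x+y)=\int_{K^x}\frac{dz}{(1-\langle y,z\rangle)^{n+1}},
\qquad x,\ x+y\in\mathrm{int}(K).
\end{equation}
It shows that $\Phi$ is smooth and has positive definite Hessian. The relation of this
Hessian to the covariance of $K^x$ was exploited by Klartag [Kl]. Moreover
$\Phi(x)\to\infty$ as $x\to\partial K$, because $K^x$ contains a fixed ball and a point of
norm $1/\mathrm{dist}(x,\partial K)$.}

\medskip
The next two lemmas allow us to pass from surfaces to layers and back.

\head{Lemma 2}
{\it Let $T_n=2^n(n+1)^nv_n^2$. For $s>T_n/|K|$, the set $S(K,s)$ is a convex body whose
boundary is smooth and has positive curvature. Moreover:

(i) For every Borel function $\varphi\ge0$ and every $t\ge T_n/|K|$,
$$\int_{K\setminus S(K,t)}\varphi\,dx\le
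C\int_t^\infty\Bigl(\int_{\partial S(K,s)}\varphi\,d\omega_{S(K,s)}\Bigr)
\frac{ds}{s^{1+\frac2{n+1}}}.$$

(ii) If $B(0,1)\subseteq K\subseteq B(0,n)$, then the ratio of any two principal
curvatures at a point of $\partial S(K,s)$ is at most $Cs^3$.}

\head{Proof}
Fix $x\in\mathrm{int}(K)$. Let $b$ be the centroid and $\Sigma$ the covariance matrix of
$K^x$. Differentiating (3) at $y=0$ gives
\begin{equation}
\nabla\Phi=(n+1)\Phi\,b,\qquad
D^2\Phi=(n+1)(n+2)\,\Phi\,(\Sigma+b\otimes b).
\end{equation}
The ellipsoid ${\cal E}=\{z:\langle\Sigma^{-1}z,z\rangle\le1\}$ satisfies
$b+{\cal E}\subseteq K^x\subseteq b+(n+1){\cal E}$, see [K-L-S]. Hence
$|{\cal E}|\ge(n+1)^{-n}\Phi$ and $\det\Sigma\ge c\,\Phi^2$.

If $\langle\Sigma^{-1}b,b\rangle\le\frac14$, then $\frac12{\cal E}\subseteq K^x$. By
polarity,
$$|K|\le 2^nv_n^2/|{\cal E}|\le T_n/\Phi(x).$$
This applies at the minimum point of $\Phi$, where $b=0$. So for $s>T_n/|K|$ the set
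$S(K,s)$ is a convex body, and $\langle\Sigma^{-1}b,b\rangle>\frac14$ on its boundary.
In particular $\nabla\Phi\ne0$ there. The second fundamental form is the restriction of
$D^2\Phi/\|\nabla\Phi\|$ to $b^\perp$, which is positive definite.

(i) The restriction of the form $\Sigma$ to $b^\perp$ has determinant
$\det\Sigma\,\langle\Sigma^{-1}b,b\rangle/\|b\|^2$. By (4), the Gauss curvature of
$\partial S(K,s)$ therefore satisfies
$$\kappa\,\|\nabla\Phi\|^{n+1}=(n+1)^{n+1}(n+2)^{n-1}s^{n+1}\det\Sigma\,
\langle\Sigma^{-1}b,b\rangle\ \ge\ c\,s^{n+3}.$$
Thus $\|\nabla\Phi\|^{-1}\le Cs^{-1-\frac2{n+1}}\kappa^{\frac1{n+1}}$, and (i) follows from
the coarea formula.

(ii) Here $B(0,\frac1{2n})\subseteq K^x$. As $K^x$ is convex and has volume $s$, it lies in
$B(0,Cs)$. So the eigenvalues of $D^2\Phi=(n+1)(n+2)\int_{K^x}z\otimes z\,dz$ lie between
$c$ and $Cs^3$.

\medskip
We need only one half of (2), but in a local form.

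\head{Lemma 3}
{\it For every convex body $K$ and every continuous $\varphi\ge0$,
$$\liminf_{t\to\infty}\ t^{\frac2{n+1}}\int_{K\setminus S(K,t)}\varphi\,dx\ \ge\
c\int_{\partial K}\varphi\,d\omega_K.$$}

\head{Proof}
We may assume that $0\in\mathrm{int}(K)$. Let $x\in\partial K$ be a point of twice
differentiability with $\kappa(x)>0$. Put $x_\varepsilon=(1-\varepsilon)x$ and
$d=\varepsilon\langle x,N(x)\rangle$. We first show that, for small $\varepsilon$,
\begin{equation}
\Phi(x_\varepsilon)\ge c\,\kappa(x)^{\frac12}\,d^{-\frac{n+1}2}.
\end{equation}

Take orthonormal coordinates $(y,z)\in\R^m\times\R$ centered at $x$, with
$K\subseteq\{z\ge0\}$. Near $x$ the boundary is given by
$z=\frac12\langle Hy,y\rangle+o(\|y\|^2)$, where $\det H=\kappa(x)$. For small $d$, convexity
shows that $\|H^{1/2}y\|\le2\sqrt d$ on $K\cap\{z\le d\}$. Contracting towards $x$, we get
$$\|H^{1/2}y\|\le2\sqrt d\,\Bigl(1+\frac zd\Bigr)\qquad\mbox{for all }(y,z)\in K.$$
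The point $x_\varepsilon$ has coordinates $(y_\varepsilon,d)$, so
$\|H^{1/2}y_\varepsilon\|\le2\sqrt d$. Suppose that $\|H^{-1/2}a\|\le\frac1{8\sqrt d}$ and
$\frac1{4d}\le\beta\le\frac1{2d}$. Then for $(y,z)\in K$
$$\langle a,y-y_\varepsilon\rangle-\beta(z-d)\le
\frac14\Bigl(1+\frac zd\Bigr)+\frac14-\frac z{4d}+\frac12=1.$$
So all these vectors $(a,-\beta)$ belong to $K^{x_\varepsilon}$, and their volume gives (5).

By (5), for large $t$ the point $x_\varepsilon$ lies outside $S(K,t)$ whenever
$$0<\varepsilon\langle x,N(x)\rangle<c\,\kappa(x)^{\frac1{n+1}}\,t^{-\frac2{n+1}}.$$
The lemma now follows from Fatou's lemma and the formula
$$\int_K\psi\,dx=\int_{\partial K}\int_0^1\psi(x_\varepsilon)(1-\varepsilon)^{n-1}
d\varepsilon\ \langle x,N(x)\rangle\,d\mu_K(x),$$
applied to $\psi=\varphi\,1_{K\setminus S(K,t)}$.

\bigskip
We turn to smooth surfaces. Let $U\subseteq\R^m$ be open and convex, and let $u$ be a smooth
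function on $U$ whose Hessian $H(x)$ is positive definite. Then $\nabla u$ is a
diffeomorphism onto its image. We put
$$\gamma(x)=(x,u(x)),\qquad w(x)=(\det H(x))^{\frac1{n+1}},\qquad d\omega=w\,dx.$$
Thus $\omega$ is the affine surface measure of the graph, in the coordinates $x$. For a
function $g$ on $U$, we denote by $g\omega$ the image of the measure $g\,d\omega$ under
$\gamma$. No constant below depends on $U$ or $u$.

For $x,y_1,\dots,y_m\in U$ let
$$\Psi(x,y_1,\dots,y_m)=\bigl(\gamma(y_1)-\gamma(x),\dots,\gamma(y_m)-\gamma(x)\bigr),$$
$$\Delta=\co[\nabla u(x),\nabla u(y_1),\dots,\nabla u(y_m)].$$
When $n=3$ we also use the following notation. For $\theta\in S^1$ let
$$k_x(\theta)=\langle H(x)\theta^\perp,\theta^\perp\rangle,\qquad
\Theta_x(\theta)=\frac{w(x)^2}{k_x(\theta)}.$$
The polar formula for the area of the Dupin ellipse gives
\begin{equation}
\int_{S^1}\Theta_x(\theta)\,d\theta=2\pi.
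\end{equation}
For $x\ne y$ we write $\nabla u(x)-\nabla u(y)=r\theta$ with $r>0$ and $\theta\in S^1$.
Given an integrable Borel function $\rho\ge0$ on $\R^2$, we put
$$R(x,y)=\int_r^\infty\rho(\nabla u(y)+s\theta)\,s\,ds.$$

\head{Lemma 4}
{\it (i) For every probability measure $\rho$ on $\R^m$ and every Borel set
$\Omega\subseteq\R^n$,
$$m!\int_{\Psi^{-1}(\Omega^m)}|\Delta|\,\rho(\Delta)\ dx\,dy_1\dots dy_m\le|\Omega|^m.$$

(ii) Let $n=3$. For all non-negative Borel functions $\rho\in L^1(\R^2)$ and
$F\in L^1(\R^3)$,
$$\int_U\int_UF(\gamma(x)+\gamma(y))\,k_x(\theta)\,R(x,y)\,dx\,dy\le\|F\|_1\|\rho\|_1.$$}

\head{Remark}
{\it Part (i) replaces a bound on the multiplicity of $\Psi$. No such bound exists, even for
small $C^2$-perturbations of the paraboloid. Let $n=3$ and
$u(x)=\|x\|^2+\varepsilon\chi(x_1)\sin(Nx_2)$, where $\chi$ is supported in
$(\frac32,\frac52)$, $\chi(2)=1$ and $\varepsilon N^2$ is small. The triples
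$x=(0,j\pi/N)$, $y_1=x+(1,0)$, $y_2=x+(2,0)$, with $j$ an integer, are regular points of
$\Psi$ and all have the same image.}

\head{Proof of Lemma 4}
(i) In the variables $x$ and $a_i=y_i-x$, the map $\Psi$ has the components $a_i$ and
$u(x+a_i)-u(x)$. So its Jacobian has absolute value
$$|\det(\nabla u(y_1)-\nabla u(x),\dots,\nabla u(y_m)-\nabla u(x))|=m!\,|\Delta|.$$
By the area formula, it is enough to show that distinct points with the same image under
$\Psi$ have disjoint simplices.

Two such points have the same $a_1,\dots,a_m$ and different base points $x\ne x'$. Put
$a_0=0$. For $i=0,\dots,m$, strict convexity and the equality of the images give
$$\langle\nabla u(x+a_i),x'-x\rangle<u(x'+a_i)-u(x+a_i)=u(x')-u(x).$$
Hence $\langle z,x'-x\rangle<u(x')-u(x)$ for every $z$ in the first simplex. By symmetry,
the reverse strict inequality holds on the second simplex. So they are disjoint.

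(ii) Let $e=\nabla u(x)-\nabla u(y)=r\theta$. For $x\ne y$ and $s>1$ put
$$T(x,y,s)=\bigl(\gamma(x)+\gamma(y),\ \nabla u(y)+se\bigr)\in\R^3\times\R^2.$$
Fix $a=x+y$ and let $\phi(x)=u(x)+u(a-x)$. This function is convex and $\nabla\phi(x)=e$.
The remaining components of $T$ are
$$\phi(x)\qquad\mbox{and}\qquad z=\nabla u(x)+(s-1)\nabla\phi(x).$$
If $x'\ne x$ and $\phi(x')=\phi(x)$, then $\langle\nabla\phi(x),x'-x\rangle\le0$, and so
$\langle z,x'-x\rangle<u(x')-u(x)$. As in (i), the point $z$ cannot also arise from $x'$.
Since $e\ne0$, it follows that $T$ is injective. Its Jacobian has absolute value
$$\bigl\langle(sH(x)+(s-1)H(y))\,e^\perp,e^\perp\bigr\rangle\ \ge\ s\,r^2k_x(\theta).$$
Now integrate $F\otimes\rho$ over the image of $T$, and use
$$\int_1^\infty\rho(\nabla u(y)+se)\,s\,r^2\,ds=R(x,y).$$

\medskip
To apply Lemma 4 (i) we need a measure $\rho$ that charges many simplices. We obtain it by
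the greedy construction of weak nets in [A-B-F-K]. It rests on the selection theorem of
B\'ar\'any [Ba], which we use in the form due to Gromov [Gr] (see also [Ka]):

{\it for every absolutely continuous probability measure on $\R^m$, some point lies in the
convex hull of $n=m+1$ independent samples with probability at least $1/n!$.}

\head{Lemma 5}
{\it Let $\nu$ be an absolutely continuous probability measure on $\R^m$ and $\delta>0$.
There is a probability measure $\rho$ on $\R^m$ with the following property.

Let $A$ be a Borel set with $\alpha=\nu(A)>0$, on which the density of $\nu$ lies between
two positive numbers of ratio at most $2^n$. Let $z_0\in\R^m$, and let $z_1,\dots,z_m$ be
independent with law $\nu|_A/\alpha$. Then, with probability at least $c$, the simplex
$\Delta=\co[z_0,\dots,z_m]$ satisfies
$$\rho(\Delta)\ge c\,\alpha^{n+\delta}\qquad\mbox{and}\qquad|\Delta|\ge c\,|A|.$$}

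\head{Proof}
Put $\beta=1/n!$. By an $A$-simplex we mean the convex hull of $n$ independent points with
law $\nu|_A/\nu(A)$.

For each integer $k\ge0$ we build a finite set $N_k$, starting from the empty set. Suppose
that for some $A$ with $\nu(A)\ge2^{-k}$, an $A$-simplex meets the current set with
probability less than $\beta/2$. Then we add a point that lies in an $A$-simplex with
probability at least $\beta$. This raises the probability that an $\R^m$-simplex meets the
set by at least $2^{-kn}\beta/2$. So the process stops after at most $2^{kn+1}/\beta$ steps.
At the end, an $A$-simplex meets $N_k$ with probability at least $\beta/2$ whenever
$\nu(A)\ge2^{-k}$.

Let $\rho_k$ be the uniform probability measure on $N_k$, and
$$\rho=(1-2^{-\delta})\sum_{k\ge0}2^{-k\delta}\rho_k.$$
Given $A$, take the least $k$ with $2^{-k}\le\alpha$. Each point of $N_k$ has
$\rho$-measure at least $c\,\alpha^{n+\delta}$. Any simplex is covered by the convex hulls
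of $z_0$ and its $n$ facets. Hence $\Delta$ meets $N_k$ with probability at least
$\beta/2n$, and in that case the first inequality holds.

For the second inequality we use a rearrangement argument, as in Christ [Ch]. Translate so
that $z_0=0$. The joint density of $z_1,\dots,z_m$ is at most $2^{nm}|A|^{-m}$. Consider
$$|A|^{-m}\,\bigl|\{(z_1,\dots,z_m)\in A^m:|\det(z_1,\dots,z_m)|\le\eta|A|\}\bigr|.$$
When the projections of the $z_i$ to a hyperplane through $0$ are fixed, the determinant is
a linear form in the remaining $m$ coordinates. By the Brascamp--Lieb--Luttinger inequality
[B-L-L], the displayed quantity does not decrease under Steiner symmetrization of $A$ in that
hyperplane. It is therefore at most its value for a centered ball. That value depends only
on $m$ and $\eta$, and tends to $0$ with $\eta$. So for small $c$, the event
$|\Delta|<c|A|$ has probability at most $\beta/4n$. Both inequalities then hold with
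probability at least $\beta/4n$.

\medskip
For a Borel set $E\subseteq U$, let $\tau^+$ and $\tau^-$ be the images of
$\omega|_E\times\omega|_E$ under the maps $\gamma(y)+\gamma(x)$ and $\gamma(y)-\gamma(x)$.
The following proposition shows that these measures cannot concentrate on small sets.

\head{Proposition 6}
{\it Let $0<M=\omega(E)<\infty$ and $V=M^{\frac{n+1}{n-1}}$. Let $\Omega\subseteq\R^n$ be a
Borel set.

(i) For every $\delta>0$,
$$\tau^-(\Omega)\le CM^2\Bigl(\frac{|\Omega|}V\Bigr)^{\frac{n-1}{2n+\delta}}.$$

(ii) If $n=3$, then
$$\tau^+(\Omega)\le4\sqrt\pi\,M^2\Bigl(\frac{|\Omega|}V\Bigr)^{\frac12}.$$}

\head{Proof}
(i) Interchanging $x$ and $y$ replaces $\Omega$ by $-\Omega$. So it is enough to estimate
the measure of the pairs with $w(y)\ge w(x)$. For $x\in E$ and $j\ge0$ let
$$E_j(x)=\{y\in E:\gamma(y)-\gamma(x)\in\Omega,\ \ 2^jw(x)\le w(y)<2^{j+1}w(x)\},$$
and $\alpha_j(x)=\omega(E_j(x))/M$. We have to estimate
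$M\sum_j\int_E\alpha_j\,d\omega$.

Let $\nu$ be the image of $\omega|_E/M$ under $\nabla u$. Since $\det H=w^{n+1}$, its density
at the point $\nabla u(y)$, $y\in E$, is $w(y)^{-n}/M$. Let $\rho$ be the measure of Lemma 5.

Fix $x$ and $j$ with $\alpha=\alpha_j(x)>0$, and put $\lambda=2^jw(x)$. The set
$A=\nabla u(E_j(x))$ satisfies the hypothesis of Lemma 5, with $\nu(A)=\alpha$ and
$|A|\ge\lambda^nM\alpha$. We apply the lemma with $z_0=\nabla u(x)$. It gives a subset of
$E_j(x)^m$ of $\omega^m$-measure at least $c(M\alpha)^m$ on which
$$|\Delta|\,\rho(\Delta)\ge c\,\lambda^nM\alpha^{n+1+\delta}.$$
The Lebesgue measure of this subset is at least $c(M\alpha/\lambda)^m$. Therefore
$$\int_{E_j(x)^m}|\Delta|\,\rho(\Delta)\,dy_1\dots dy_m\ \ge\
c\,2^jw(x)\,M^n\alpha_j(x)^{2n+\delta}.$$
We integrate in $x$. By Lemma 4 (i),
$$2^jM^n\int_E\alpha_j^{2n+\delta}\,d\omega\le C|\Omega|^m.$$
Since $M^{n+1}=V^m$, H\"older's inequality gives
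$$\frac1M\int_E\alpha_j\,d\omega\le
C\Bigl(2^{-j}\frac{|\Omega|^m}{V^m}\Bigr)^{\frac1{2n+\delta}}.$$
Summing over $j$ proves (i).

(ii) Let $\rho$ be the density of the image of $\omega|_E$ under $\nabla u$, so that
$\|\rho\|_1=M$. Let $\lambda>0$. Call a pair $(x,y)\in E^2$ bad if
$$\lambda R(x,y)<\Theta_y(\theta)\qquad\mbox{or}\qquad\lambda R(y,x)<\Theta_x(\theta).$$

Fix $y$ and use polar coordinates centered at $\nabla u(y)$. On the ray of direction
$\theta$, the number $R(x,y)$ is the mass beyond $r$ of the measure
$\rho(\nabla u(y)+s\theta)\,s\,ds$. So the part of this ray on which the first condition
holds has mass at most $\Theta_y(\theta)/\lambda$. By (6), the set of $x\in E$ satisfying
the first condition has $\omega$-measure at most $2\pi/\lambda$. By symmetry, the bad pairs
have measure at most $4\pi M/\lambda$.

For the other pairs,
$$w(x)w(y)=\sqrt{k_xk_y\Theta_x\Theta_y}\le
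\frac\lambda2\bigl(k_xR(x,y)+k_yR(y,x)\bigr),$$
where $k_x,k_y,\Theta_x,\Theta_y$ are evaluated at $\theta$. These functions are even, so
interchanging $x$ and $y$ does not affect their values. Lemma 4 (ii) with $F=1_\Omega$ now
gives
$$\tau^+(\Omega)\le\lambda M|\Omega|+\frac{4\pi M}\lambda.$$
We optimize in $\lambda$ and note that $V=M^2$.

\bigskip
We can now prove the universal restriction theorem. Put
$$p_3=\frac43,\qquad p_n=\frac{4n}{3n+1}\quad\mbox{for }n\ge4.$$

\head{Theorem 7}
{\it Let $n\ge3$, $1<p<p_n$ and $q=\frac{n-1}{n+1}\,p'$. There is a constant $C=C(n,p)$
such that for every convex body $K$ in $\R^n$ and every $t>0$,
\begin{equation}
\int_{K\setminus S(K,t)}|\hat f|^q\,dx\le C\,t^{-\frac2{n+1}}\,\|f\|_p^q,
\end{equation}
and
\begin{equation}
\int_{\partial K}|\hat f|^q\,d\omega_K\le C\,\|f\|_p^q.
\end{equation}}

\head{Remarks}
{\it (i) The relation between $p$ and $q$ is forced by scaling. By (2), the power of $t$ in
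(7) cannot be improved.

(ii) For a polytope $\omega_K=0$, so (8) is empty, while (7) is not. If only (8) is wanted,
it can also be deduced from the smooth case by mollification.

(iii) By John's theorem there is $f$ with $\hat f=1$ on $K$ and $\|f\|_p\le C|K|^{1/p'}$.
Then (8) reads $O_1(K)\le C|K|^{\frac{n-1}{n+1}}$. This is the consequence noticed in
[C-Z].}

\head{Proof of Theorem 7}
\noindent\underline{Claim}

Inequality (8) holds if $\partial K$ is smooth and has positive curvature.

\smallskip
\noindent\underline{Proof of the Claim}

Up to a null set, $\partial K$ is the union of two graphs of the kind considered above. So
it is enough to treat one of them.

Let $E$, $M$ and $V$ be as in Proposition 6. If $n=3$, put $\tau=\tau^+$ and
$\vartheta=\frac12$. If $n\ge4$, put $\tau=\tau^-$ and
$\vartheta=\frac{n-1}{2n+\delta}$, with $\delta$ so small that $p'>2/\vartheta$. This is
possible because $p_n'=\frac{4n}{n-1}$. In both cases
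$$\tau(\Omega)\le CM^2(|\Omega|/V)^\vartheta,\qquad
|\hat\tau|=|\widehat{1_E\omega}|^2,\qquad p'>2/\vartheta\ge4.$$
In particular $\tau$ has a density $h$, with $\|h\|_1=M^2$. Taking
$\Omega=\{h>\lambda\}$, we get
$$|\{h>\lambda\}|\le CV\min\Bigl\{\frac{M^2}{V\lambda},\
\Bigl(\frac{M^2}{V\lambda}\Bigr)^{\frac1{1-\vartheta}}\Bigr\}.$$
Define $s$ by $s'=p'/2$. Then $1<s<\frac1{1-\vartheta}\le2$, and integration in $\lambda$
gives $\|h\|_s\le CM^2V^{-1/s'}$. By the Hausdorff--Young inequality,
$$\|\widehat{1_E\omega}\|_{p'}\le CMV^{-1/p'}=C\,\omega(E)^{1/q'}.$$

So the operator $g\mapsto\widehat{g\omega}$ is of restricted type $(q',p')$ for every
$p\in(1,p_n)$. The points $(1/q',1/p')$ fill an open line segment, and $q'<2<p'$. The
Marcinkiewicz theorem for restricted types [S-W, Chapter V] gives
$$\|\widehat{g\omega}\|_{p'}\le C\|g\|_{L^{q'}(\omega)}.$$
The constant depends only on the exponents and the restricted bounds, hence only on $n$
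and $p$. The Claim is the dual inequality.

\smallskip
Now let $K$ be arbitrary. If $t\ge T_n/|K|$, we apply Lemma 2 (i) to $\varphi=|\hat f|^q$
and the Claim to each body $S(K,s)$. This gives
$$\int_{K\setminus S(K,t)}|\hat f|^q\,dx\le
C\|f\|_p^q\int_t^\infty s^{-1-\frac2{n+1}}\,ds,$$
which is (7). If $t<T_n/|K|$, the inequalities of H\"older and Hausdorff--Young give
\begin{equation}
\int_K|\hat f|^q\,dx\le|K|^{\frac2{n+1}}\|\hat f\|_{p'}^q\le
C\,t^{-\frac2{n+1}}\|f\|_p^q.
\end{equation}
Finally, (8) follows from (7) and Lemma 3. This proves the Theorem.

\bigskip
Our last result concerns the Stein--Tomas exponent in $\R^3$. Its proof begins with the
Cauchy--Schwarz inequality on the fibers of a convolution, as in Foschi's treatment of the
paraboloid [Fo]. The weight on the fibers is supplied by Lemma 4 (ii).

\head{Theorem 8}
{\it There is an absolute constant $C$ such that for every convex body $K$ in $\R^3$ and
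every $t>0$,
\begin{equation}
\int_{K\setminus S(K,t)}|\hat f|^2\,dx\le
C\,t^{-\frac12}\sqrt{\log(2+t|K|)}\ \|f\|_{4/3}^2.
\end{equation}
If $\partial K$ is smooth, with principal curvatures $\kappa_1\ge\kappa_2>0$, then also
\begin{equation}
\int_{\partial K}\frac{|\hat f|^2}{\sqrt{\log(1+\kappa_1/\kappa_2)}}\ d\omega_K\le
C\,\|f\|_{4/3}^2.
\end{equation}}

\head{Remark}
{\it By Lemma 3, inequality (10) without the logarithm would give (1) at $p=\frac43$ for all
convex bodies in $\R^3$. By (11), this endpoint does hold uniformly over smooth convex
surfaces on which $\kappa_1/\kappa_2$ is bounded by a given number.}

\head{Proof of Theorem 8}
Consider a graph as above. Let $L(x)$ be the logarithm of $1$ plus the ratio of the larger
to the smaller eigenvalue of $H(x)$. Then $\log(1+\max\Theta_x)\le L(x)$.

\smallskip
\noindent\underline{Claim}

For bounded $g$ with compact support in $U$,
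$$\|\widehat{g\omega}\|_4^2\le C\int_U|g|^2L^{1/2}\,d\omega.$$

\noindent\underline{Proof of the Claim}

By Plancherel's theorem, we have to estimate $\|g\omega*g\omega\|_2$. We may assume that
$g\ge0$ and that $d\sigma=g^2L^{1/2}d\omega$ is a probability measure. Let $\rho$ be the
density of the image of $\sigma$ under $\nabla u$. With the corresponding function $R$, put
$\tilde R=R+\frac1{2\pi}$.

We apply Lemma 4 (ii) to $\rho+(\pi N^2)^{-1}1_{B(0,N)}$ and let $N\to\infty$. By Fatou's
lemma, for $F\ge0$,
$$\iint F(\gamma(x)+\gamma(y))^2\,k_x\tilde R(x,y)\,dx\,dy\le2\|F\|_2^2.$$
The same holds with $k_y\tilde R(y,x)$, and hence with the geometric mean
$$W=\bigl(k_x\tilde R(x,y)\,k_y\tilde R(y,x)\bigr)^{1/2}.$$
The Cauchy--Schwarz inequality with the weight $W$ gives
$$\Bigl(\int F\,d(g\omega*g\omega)\Bigr)^2\le2\|F\|_2^2\ I,\qquad
I=\iint\frac{g(x)^2g(y)^2w(x)^2w(y)^2}{W}\,dx\,dy.$$
Since $w(x)w(y)=\sqrt{k_xk_y\Theta_x\Theta_y}$,
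$$I=\iint\Bigl(\frac{\Theta_y}{L(y)\tilde R(x,y)}\cdot
\frac{\Theta_x}{L(x)\tilde R(y,x)}\Bigr)^{\frac12}d\sigma(x)\,d\sigma(y)
\le\iint\frac{\Theta_y}{L(y)\tilde R(x,y)}\,d\sigma(x)\,d\sigma(y).$$
The last step uses the arithmetic-geometric mean inequality and symmetry.

Fix $y$ and put $R_0(\theta)=\int_0^\infty\rho(\nabla u(y)+s\theta)\,s\,ds$. Then
$\int_{S^1}R_0\,d\theta=1$. We integrate first along the rays from $\nabla u(y)$, and then
use (6) and Jensen's inequality:
\begin{align*}
\int\frac{\Theta_y(\theta)}{\tilde R(x,y)}\,d\sigma(x)
&=\int_{S^1}\Theta_y\log(1+2\pi R_0)\,d\theta\\
&\le2\pi\log\Bigl(1+\int_{S^1}\Theta_yR_0\,d\theta\Bigr)\le2\pi L(y).
\end{align*}
So $I\le2\pi$, which proves the Claim.

\smallskip
By duality, the Claim gives
$$\int_U|\hat f\circ\gamma|^2L^{-1/2}\,d\omega\le C\|f\|_{4/3}^2.$$
A smooth boundary with positive curvature is covered by those parts of its six coordinate
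graphs on which $\|\nabla u\|\le\sqrt2$. There the ratio of the eigenvalues of $H$ is within
a factor $3$ of $\kappa_1/\kappa_2$. This proves (11).

It remains to prove (10). Under an affine map of determinant $D$, the function $\Phi$ is
divided by $|D|$. So $t|K|$ is invariant, and so is the form of (10). By John's theorem, we
may assume that $B(0,1)\subseteq K\subseteq B(0,3)$. For $t<T_3/|K|$ we argue as in (9).
For $s>T_3/|K|$, Lemma 2 (ii) and (11) give
$$\int_{\partial S(K,s)}|\hat f|^2\,d\omega_{S(K,s)}\le
C\sqrt{\log(2+s)}\ \|f\|_{4/3}^2.$$
We insert this in Lemma 2 (i) and use
$$\int_t^\infty s^{-\frac32}\sqrt{\log(2+s)}\,ds\le C\,t^{-\frac12}\sqrt{\log(2+t)}.$$
As $|K|\ge1$, this proves (10) and thus the Theorem.

\begin{thebibliography}{A-B-F-K}

\bibitem[A-S]{AS} F. Abi-Khuzam and B. Shayya, Fourier restriction to convex surfaces of
revolution in $\R^3$, Publ. Mat. 50 (2006).

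\bibitem[A-B-F-K]{ABFK} N. Alon, I. B\'ar\'any, Z. F\"uredi and D. Kleitman, Point
selections and weak $\varepsilon$-nets for convex hulls, Combin. Probab. Comput. 1 (1992).

\bibitem[Ba]{Ba} I. B\'ar\'any, A generalization of Carath\'eodory's theorem, Discrete
Math. 40 (1982).

\bibitem[B-L-L]{BLL} H. J. Brascamp, E. H. Lieb and J. M. Luttinger, A general
rearrangement inequality for multiple integrals, J. Funct. Anal. 17 (1974).

\bibitem[C-K-Z 1]{CKZ1} A. Carbery, C. Kenig and S. Ziesler, Restriction for flat surfaces
of revolution in $\R^3$, Proc. Amer. Math. Soc. 135 (2007).

\bibitem[C-K-Z 2]{CKZ2} A. Carbery, C. Kenig and S. Ziesler, Restriction for homogeneous
polynomial surfaces in $\R^3$, Trans. Amer. Math. Soc. 365 (2013).

\bibitem[C-Z]{CZ} A. Carbery and S. Ziesler, Restriction and decay for flat hypersurfaces,
Publ. Mat. 46 (2002).

\bibitem[Ch]{Ch} M. Christ, Estimates for the $k$-plane transform, Indiana Univ. Math. J.
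33 (1984).

\bibitem[Fo]{Fo} D. Foschi, Maximizers for the Strichartz inequality, J. Eur. Math. Soc. 9
(2007).

\bibitem[Gr]{Gr} M. Gromov, Singularities, expanders and topology of maps. Part 2, Geom.
Funct. Anal. 20 (2010).

\bibitem[K-L-S]{KLS} R. Kannan, L. Lov\'asz and M. Simonovits, Isoperimetric problems for
convex bodies and a localization lemma, Discrete Comput. Geom. 13 (1995).

\bibitem[Ka]{Ka} R. Karasev, A simpler proof of the
Boros--F\"uredi--B\'ar\'any--Pach--Gromov theorem, Discrete Comput. Geom. 47 (2012).

\bibitem[Kl]{Kl} B. Klartag, Isotropic constants and Mahler volumes, Adv. Math. 330 (2018).

\bibitem[L-O]{LO} S. Lee and S. Oh, Damping oscillatory integrals of convex analytic
functions, preprint (2025).

\bibitem[Li]{Li} J. Li, $L^2$ affine Fourier restriction theorems for smooth surfaces in
$\R^3$, preprint (2022).

\bibitem[M-W 1]{MW1} M. Meyer and E. Werner, The Santal\'o-regions of a convex body, Trans.
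Amer. Math. Soc. 350 (1998).

\bibitem[M-W 2]{MW2} M. Meyer and E. Werner, On the $p$-affine surface area, Adv. Math. 152
(2000).

\bibitem[O 1]{O1} D. Oberlin, Fourier restriction for affine arclength measures in the
plane, Proc. Amer. Math. Soc. 129 (2001).

\bibitem[O 2]{O2} D. Oberlin, A uniform Fourier restriction theorem for surfaces in $\R^3$,
Proc. Amer. Math. Soc. 132 (2004).

\bibitem[O 3]{O3} D. Oberlin, A uniform Fourier restriction theorem for surfaces in $\R^d$,
Proc. Amer. Math. Soc. 140 (2012).

\bibitem[Sh]{Sh} B. Shayya, An affine restriction estimate in $\R^3$, Proc. Amer. Math.
Soc. 135 (2007).

\bibitem[Sj]{Sj} P. Sj\"olin, Fourier multipliers and estimates of the Fourier transform of
measures carried by smooth curves in $\R^2$, Studia Math. 51 (1974).

\bibitem[S-W]{SW} E. M. Stein and G. Weiss, Introduction to Fourier Analysis on Euclidean
Spaces, Princeton University Press (1971).

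\end{thebibliography}

\end{document}
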